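\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\GG}{\mathbf G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\KK}{\mathbf K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\sym}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\mathrm{et}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
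\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Chow rings of classifying spaces need not be finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a finite $p$-group, and a connected semisimple group, whose classifying space over $\C$ has an infinite Chow group modulo $p$. For $p\ge 23$ the finite group is explicit and has order $p^{18}$. This answers questions of Totaro and Krishna. The proof combines a $p$-adic vanishing theorem with cycles obtained from canonical lifts of curves of genus three.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a complex linear algebraic group. The Chow ring $CH^*BG$ of its classifying space \cite{T1} is the coefficient ring of equivariant intersection theory \cite{EG}. Equivariant Riemann--Roch theorems, such as those of Krishna \cite{Kr}, describe completions of rational equivariant $K$-theory by modules over such rings. The rings $H^*(BG,\Z)$, $R(G)$ and $CH^*BG\otimes\Q$ are all finitely generated. Whether $CH^*BG$ itself is finitely generated has been a basic open problem. It has been posed in two forms.

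\begin{itemize}
\item Totaro \cite[Chapter 18]{T2}, \cite[\S3]{T3} asks whether $CH^iBG$ is finitely generated for every finite group $G$ over an algebraically closed field.
\item Krishna \cite[Remark 2.2]{Kr} asks whether $CH^*BG\to CH^*BH$ is a finite map for connected groups $H\subset G$. This is true rationally, and it is true for integral representation rings.
\end{itemize}

The best previous results are due to Totaro. The ring $CH^*BG$ is always generated in bounded degree \cite[\S14]{T1}. It is finitely generated for many groups, including all $p$-groups of order at most $p^4$ \cite{T2}. In the other direction, there are finite groups $G$ and fields $F$ for which $CH^i(BG_F)/p$ is infinite \cite[Corollary 3.2]{T3}. Those fields are infinite composita of function fields, and the algebraically closed case is explicitly left open there. Finite generation is still recorded as unknown in \cite{Zi}.

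We answer both questions in the negative. Let $k$ be any algebraically closed field of characteristic zero and let $p$ be any prime.

\begin{mainthm}\label{A}
There are a finite $p$-group $G$ of nilpotency class two and an integer $i$ such that $CH^i(BG_k)/p$ is infinite.

If $p\ge23$, this holds for some $i\le 9p-13$ with $G=B_p\times B_p\times B_p$. Here $B_p$ is the free group of exponent $p$ and class two on three generators, which has order $p^6$.
\end{mainthm}

\begin{mainthm}\label{B}
There are a connected semisimple group $H$ over $k$ and an integer $i$ such that $CH^i(BH)/p$ is infinite. One can take $H$ to be a central quotient of a product of groups $\SL_{p^e}$.
\end{mainthm}

It follows that these Chow rings are not noetherian. For any embedding $H\subset\GL_n$, the map $CH^*B\GL_n\to CH^*BH$ is not finite. For $G$ and $i$ as in Theorem~\ref{A}, the natural maps from $CH^iBG$ to $H^{2i}(G,\Z)$ and to the graded representation ring have infinite kernels. We have not tried to minimize the groups or the degrees, and we do not treat positive characteristic.

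\subsection*{Method}
We study varieties with three classes $x_1,x_2,x_3\in H^1(-,\Z/p^r)$ whose pairwise products are algebraic. This condition forces the $p$-adic Hodge--Tate images of the $x_i$ to be nearly proportional, so $x_1x_2x_3$ behaves like a class of Hodge type $(1,2)$. The product of three such classes has degree $9$, and a nonzero multiple of it vanishes on every fivefold. Integrating this multiple over a $4$-cycle defined over a field $L$ gives a Galois character of $L$. The character depends only on the rational equivalence class of the cycle over $\overline L$. If the Chow group were finitely generated, all these characters would vanish once $L$ contained one fixed finitely generated field. We construct cycles for which they do not.

Combining a $p$-adic obstruction with Galois invariants of cycles is the strategy of Bloch--Esnault \cite{BE} and Schoen \cite{Sc}. It was developed in \cite{RS,T4} using the genus three cycles of Ceresa and Nori. Those arguments concern varieties with a holomorphic $3$-form, whereas our varieties are unirational and our classes are torsion. Encoding relations between symbols by groups of class two goes back to Saltman and Bogomolov. The passage to connected groups uses a localization argument in the manner of Duflot and Lannes; compare \cite{He}.

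\subsection*{Conventions}
Chow groups modulo $p$ do not change under extension of algebraically closed fields of characteristic zero \cite[Corollary 2.3.3]{Su}. So we take $k=\C$. Cohomology is \'etale unless stated otherwise. We use $\zeta_n=e^{2\pi i/n}$ to identify $\Z/n$ with $\mu_n$, and we omit Tate twists.

\section{A quotient of a product of projective spaces}

Fix one of the following two sets of parameters. The elements $\lambda,\varpi\in\C_p$ and the integer $m$ are used only in \S\ref{sec:vanishing}.
\[
\begin{array}{llllll}
\text{(I)}& p\ge23,& r=s=1,&\lambda=p^{1/20},&\varpi=p^{1/2},&m=1;\\
\text{(II)}& p\text{ arbitrary},& s=37,\ r=3s,&\lambda=p^3,&\varpi=p^s,&m=6^6p^{27}.
\end{array}
\]
Put $N=p^r$ and $\Lambda=\Z/p^s$. In both cases $N\ge 23$ and
\begin{equation}\label{eq:constants}
|\lambda|<|p|^{p/(p-1)^2},\qquad |N|^{1/2}\le|\varpi|,\qquad |p^s|\le|\varpi|,\qquad 6^3m\ne0\text{ in }\Lambda .
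\end{equation}

Let $Q=(\Z/N)^3$, with coordinates $x_1,x_2,x_3$. On $V=\C^N$, let $\mathsf A$ be the cyclic permutation of the basis and let $\mathsf B=\mathrm{diag}(1,\zeta_N,\dots,\zeta_N^{N-1})$. These matrices commute up to $\zeta_N^{\pm1}$, and they define the standard subgroup $(\Z/N)^2\subset\PGL_N$. Embed $Q$ in $\PGL_N^3$ by
\[
q\longmapsto\bigl(\mathsf A^{x_i(q)}\mathsf B^{x_j(q)}\bigr)_{1\le i<j\le3}.
\]
Its preimage $\GG\subset\GL_N^3$ is a central extension of $Q$ by $T=\Gm^3$. Lifts of $q,q'\in Q$ commute if and only if $q\wedge q'=0$ in $\bigwedge^2Q$. Define
\[
Y=\mathbb P(V)^3,\qquad \Sigma=\{y\in Y: Q_y\not\subset p^sQ\},\qquad X=Y/Q,\qquad U=(Y\smallsetminus\Sigma)/Q,
\]
where $Q_y$ is the stabilizer of $y$. These varieties are defined over $\Q(\zeta_N)$, and $U$ is open in the projective variety $X$. The map $(Y\smallsetminus\Sigma)/p^sQ\to U$ is a $\Lambda^3$-torsor. We write $x_1,x_2,x_3\in H^1(U,\Lambda)$ for its coordinates, and put
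\[
\bx=x_1x_2x_3\in H^3(U,\Lambda).
\]

We will use the following standard fact. Twist $Y$ by a $Q$-torsor over a scheme $S$, with coordinates $x_i\in H^1(S,\Z/N)$. Then the factor indexed by $(i,j)$ becomes a Severi--Brauer scheme. Its Brauer class is, up to sign, the image of $x_ix_j\in H^2(S,\mu_N)$.

\begin{lem}\label{lem:codim}
The locus in $Y$ where $Q$ does not act freely has codimension at least $N/2>4$.
\end{lem}

\begin{proof}
A nonzero $q$ acts on some copy of $V$ by a nonscalar matrix $\mathsf A^a\mathsf B^b$. This matrix is conjugate to its product with $\zeta_p$. So its eigenspaces have dimension at most $N/p$.
\end{proof}

\begin{lem}\label{lem:boundary}
Let $\Sigma_0$ be a connected component of $\Sigma$. There are indices $i\ne k$ and $h\in\Lambda$ such that $x_i\equiv hx_k \pmod{p^s}$ on the stabilizer of $\Sigma_0$ in $Q$.
\end{lem}

\begin{proof}
For $y\in Y$, let $S_y\subset\GG$ be the stabilizer of any lift of $y$ to $(V\smallsetminus0)^3$. It meets $T$ trivially and maps isomorphically onto $Q_y$. In particular it is abelian, so $q\wedge q'=0$ for all $q,q'\in Q_y$.

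Call $g\in\GG$ \emph{large} if $g^N=1$ and its image in $Q$ is not in $p^sQ$. There are finitely many large elements. The set $\Sigma$ is the union of the closed sets $Y_g=\{y:g\in S_y\}$ with $g$ large. Let $C(g)$ be the subgroup of order $p^s$ in $\langle g\rangle$. We claim that $C(g)$ is the same for all large $g\in S_y$.

Choose a basis of $Q$ such that $Q_y=\langle p^{a_1}b_1,p^{a_2}b_2,p^{a_3}b_3\rangle$ with $a_1\le a_2\le a_3\le r$. Then $a_1<s$ and $a_1+a_2\ge r$. In case (I), $S_y$ has order $p$ and the claim is clear. In case (II), $a_2>2s$, so the $p^s$-th powers in $S_y$ form a cyclic group. A large $g$ has order greater than $p^{2s}$. Hence $C(g)$ is the subgroup of order $p^s$ in that cyclic group. This proves the claim.

So $y\mapsto C(g)$ is well defined on $\Sigma$ and constant on each $Y_g$. It therefore has a constant value $C_0$ on $\Sigma_0$. If $q$ stabilizes $\Sigma_0$, then a lift of $q$ normalizes $C_0$. Commutators lie in $T$ and $C_0\cap T=1$, so the lift centralizes $C_0$. The image of $C_0$ in $Q$ is generated by $p^{r-s}b$ for some $b\notin pQ$. Thus $q\wedge b\equiv0\pmod{p^s}$. Choose $k$ such that $x_k(b)$ is a unit, choose any $i\ne k$, and take $h=x_i(b)/x_k(b)$.
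\end{proof}

\section{Infinite generation for $U^3$}

Let $L$ be a field containing $\Q(\zeta_N)$. For a separated $L$-scheme $W$ of finite type, write
\[
H^n_c(W,\Lambda)=H^n\bigl(L,R\Gamma_c(W_{\overline L},\Lambda)\bigr).
\]
If $Z$ is an $L$-variety of dimension $d$, the trace $R\Gamma_c(Z_{\overline L},\Lambda)\to\Lambda[-2d]$ gives a map
\[
\textstyle\int_Z\colon H_c^{2d+1}(Z,\Lambda)\to H^1(L,\Lambda).
\]
By linearity, $\int_z\Omega$ is defined for every $d$-cycle $z$ on $W$ and every $\Omega\in H_c^{2d+1}(W,\Lambda)$. It is compatible with field extension and with proper pushforward of cycles. We use the same notation over finite fields of characteristic different from $p$.

\begin{lem}\label{lem:invariant}
If $\Omega$ vanishes on $W_{\overline L}$ and $z$ is rationally equivalent to zero on $W_{\overline L}$, then $\int_z\Omega=0$.
\end{lem}

\begin{proof}
The cycle $z$ defines a morphism $R\Gamma_c(W_{\overline L},\Lambda)\to\Lambda[-2d]$ in the derived category of Galois modules. On $H^{2d}$ this morphism is evaluation on the homology class of $z$, so it is zero. It therefore induces zero on Hochschild--Serre spectral sequences. Since $\Omega$ lies in step $F^1$ of the Hochschild--Serre filtration, its image lies in $F^2H^{2d+1}(L,\Lambda[-2d])=0$.
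\end{proof}

The next two propositions are proved in \S\ref{sec:vanishing} and \S\ref{sec:cycles}.

\begin{prop}\label{prop:vanishing}
There is a class $\Omega\in H^9_c(U^3_\C,\Lambda)$ with the following properties.
\begin{enumerate}
\item[(a)] Its image in $H^9(U^3_\C,\Lambda)$ is $c\cdot(\bx\times\bx\times\bx)$ for some nonzero $c\in\Lambda$.
\item[(b)] It vanishes in $H^9_c(W,\Lambda)$ for every closed $W\subset U^3_\C$ of dimension at most $5$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:cycles}
Let $K_0\subset\C$ be a finitely generated field containing $\zeta_N$. There are a field $K_0\subset L\subset\C$ with $\overline L=\C$, a smooth projective fourfold $Z$ over $L$, and a morphism $f\colon Z\to U_L^3$ such that $\int_Zf^*(\bx\times\bx\times\bx)\in H^1(L,\Lambda)$ has order $p^s$.
\end{prop}

\begin{thm}\label{thm:U}
The group $CH_4(U^3_\C)$ is not finitely generated.
\end{thm}

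\begin{proof}
Suppose that it is generated by cycles $z_1,\dots,z_n$. \'Etale cohomology commutes with filtered unions of base fields. So there is a finitely generated field $K_0\subset\C$ containing $\zeta_N$ over which the $z_i$ and $\Omega$ are defined and the identity in (a) holds. After a finite extension of $K_0$, we also have $\int_{z_i}\Omega=0$ for all $i$.

Take $L$, $Z$ and $f$ from Proposition~\ref{prop:cycles}. Since $Z$ is proper, (a) gives $\int_{f_*[Z]}\Omega\ne0$. Choose integers $n_i$ such that $z=f_*[Z]-\sum n_iz_i$ is rationally equivalent to zero over $\C=\overline L$. This equivalence takes place on a closed subset of dimension at most $5$. Adding its finitely many Galois conjugates gives such a subset $W$ that is defined over $L$. By (b) and Lemma~\ref{lem:invariant}, $\int_z\Omega=0$. This is a contradiction.
\end{proof}

\section{The $p$-adic vanishing theorem}\label{sec:vanishing}

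Fix a field isomorphism $\C\cong\C_p$. In this section we regard each variety $W$ as an adic space. We write $|W|$ for its topological space and $\nu\colon W_\et\to|W|$ for the morphism of sites. Let $\cR$ be the \'etale sheaf $\cO^+/\varpi$. We use four known results.

\begin{enumerate}
\item[(F1)] A constructible $\Lambda$-sheaf on a variety has the same cohomology as its pullback to the adic space \cite[Theorems 3.7.2 and 3.8.1]{Hu}.
\item[(F2)] If $W$ is projective, then $|W|$ has cohomological dimension at most $\dim W$ \cite[Proposition 2.5.8]{JP}.
\item[(F3)] If $W$ is proper and $F$ is a constructible $\Lambda$-sheaf, then the kernel and cokernel of
\[
H^n(W_\et,F)\otimes_{\Z_p}\cO_{\C_p}\to H^n(W_\et,F\otimes_{\Z_p}\cO^+)
\]
are killed by the maximal ideal of $\cO_{\C_p}$. For $\F_p$-sheaves this is \cite[Theorem 3.13]{Sz}. The general case follows by the five lemma, since $\cO^+$ is flat over $\Z_p$.
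\item[(F4)] Let $K$ be a complete valued extension of $\Q_p$ and let $\alpha\in\overline K$. There is $a\in K$ with $|\alpha-a|\le|p|^{-p/(p-1)^2}\max_\sigma|\sigma\alpha-\alpha|$, where $\sigma$ runs over $\Gal(\overline K/K)$ \cite{Ax}.
\end{enumerate}

\subsection{Vanishing symbols force proportionality}

Let $K$ be a complete rank one valued extension of $\C_p$, with valuation ring $K^\circ$ and absolute Galois group $\Gamma$. Let $K^+\subset K^\circ$ be an open valuation subring. For $f\in K^*$, let $\kappa_f\colon\Gamma\to\Z_p$ be its Kummer character.

\begin{lem}\label{lem:field}
Let $f_1,f_2,f_3\in K^*$, and suppose that the symbol algebras $(f_i,f_j)$ of degree $N$ are all split. Then there is an index $k$, and for each $i\ne k$ there are $h_i\in K^+$ and $u_i\in\overline K$, such that $|u_i|<1$ and
\[
\bigl|\lambda\bigl(\kappa_{f_i}(\sigma)-h_i\kappa_{f_k}(\sigma)\bigr)-(\sigma u_i-u_i)\bigr|<|\varpi|\qquad\text{for all }\sigma\in\Gamma.
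\]
\end{lem}

\begin{proof}
Let $\KK$ be the completion of $\overline K$. Let $M=H^1_{\mathrm{cont}}(\Gamma,\KK^\circ)$, which is a $K^\circ$-module. Choose $\lambda_0\in\C_p$ with $|\lambda_0|=|p|^{p/(p-1)^2}$.

\emph{Step 1: $\lambda_0$ kills the torsion of $M$.} A cocycle whose class is torsion has the form $\sigma\mapsto\sigma\alpha-\alpha$ with $\alpha\in\KK$. Choose $\alpha'\in\overline K$ with $|\alpha-\alpha'|\le1$. Then $|\sigma\alpha'-\alpha'|\le1$ for all $\sigma$. By (F4) there is $a\in K$ with $\lambda_0(\alpha-a)\in\KK^\circ$. The coboundary of this element is $\lambda_0$ times the given cocycle.

\emph{Step 2: if $a+b=c$ with $a,b,c\in K^\circ$ nonzero, then $a\kappa_a+b\kappa_b-c\kappa_c$ is torsion in $M$.} Let $I$ be the kernel of Fontaine's map $W(\KK^{\flat\circ})\to\KK^\circ$, and put $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$. The $\KK$-vector space $(I/I^2)[1/p]$ has the $\Gamma$-invariant basis $[\epsilon]-1$. For $n\in\Z_p$ we have $[\epsilon^n]-1\equiv n([\epsilon]-1)$ modulo $I^2$. Choose compatible systems $a^\flat,b^\flat,c^\flat$ of $p$-power roots. Then $\eta=[a^\flat]+[b^\flat]-[c^\flat]$ lies in $I$, and
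\[
\sigma\eta-\eta\equiv\bigl(a\kappa_a(\sigma)+b\kappa_b(\sigma)-c\kappa_c(\sigma)\bigr)([\epsilon]-1)\pmod{I^2}.
\]
So the cocycle is a coboundary in $\KK$, as claimed.

\emph{Step 3.} Let $M_0$ be $M$ modulo its torsion. As $K^\circ$ is a valuation ring, $M_0$ is a filtered union of free modules of finite rank. Hence $\bigwedge^2M_0$ is torsion-free. Given $t\in K\smallsetminus\{0,1\}$, apply Step 2 with $c$ a high power of $p$, $a=ct$ and $b=c(1-t)$. Since $\kappa_c=0$, the classes $\kappa_t$ and $\kappa_{1-t}$ are linearly dependent in $M_0$. So $\{f,g\}\mapsto\kappa_f\wedge\kappa_g$ defines a homomorphism $K_2(K)\to\bigwedge^2M_0$.

Since $(f_i,f_j)$ is split, $\{f_i,f_j\}\in N\cdot K_2(K)$ \cite[Theorem 15.12]{Mi}. So there is a free submodule $M_1\subset M_0$ of finite rank that contains the three classes $\kappa_{f_i}$ and satisfies $\kappa_{f_i}\wedge\kappa_{f_j}\in N\bigwedge^2M_1$. Let $(v_{il})_l$ be the coordinates of $\kappa_{f_i}$ in a basis of $M_1$. If they all vanish, take any $k$ and $h_i=0$. Otherwise choose an entry $v_{kl_0}$ such that all the ratios $v_{il}/v_{kl_0}$ lie in $K^+$, and put $h_i=v_{il_0}/v_{kl_0}$. The $2\times2$ minors of $(v_{il})$ are divisible by $N$. Therefore
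\[
|v_{il}-h_iv_{kl}|\le\min\bigl(|v_{kl_0}|,\ |N|/|v_{kl_0}|\bigr)\le|N|^{1/2}\le|\varpi| .
\]
By Step 1, $\lambda_0(\kappa_{f_i}-h_i\kappa_{f_k})\in\varpi M$. So this cocycle is congruent modulo $\varpi$ to the coboundary of an element of $\KK^\circ$. Multiply by $\lambda/\lambda_0$, which has absolute value less than $1$. Finally, approximate the resulting element of $\KK$ by an element of $\overline K$.
\end{proof}

\begin{lem}\label{lem:local}
Every point of $|U|$ has an open neighbourhood $\cV$ with the following property. There are an index $k$ and functions $h_i\in\cO^+(\cV)$, for $i\ne k$, such that $\lambda(x_i-h_ix_k)=0$ in $H^1(\cV_\et,\cR)$.
\end{lem}

\begin{proof}
Let $(K,K^+)$ be the completed residue field of the point, and lift the point to $y\in Y(\overline K)$. The Galois action on $y$ gives a homomorphism $\Gamma\to Q/Q_y$. Since $K$ contains all roots of unity, Kummer theory identifies $\Hom(\Gamma,-)$ with $K^*\otimes-$ on finite abelian groups. This functor is right exact, so the homomorphism lifts to $\rho\colon\Gamma\to Q$. Then $\sigma y=\rho(\sigma)y$ for all $\sigma$.

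Write $x_i\circ\rho\equiv\kappa_{f_i}\pmod N$. The point $y$ is a $K$-point of the corresponding twist of $Y$, so the algebras $(f_i,f_j)$ are split. Since $Q_y\subset p^sQ$, the class $x_i\in H^1(U,\Lambda)$ restricts to $\kappa_{f_i}$ modulo $p^s$, up to a sign independent of $i$. Take $h_i$ and $u_i$ from Lemma~\ref{lem:field}. By \eqref{eq:constants}, the inequalities there depend only on the characters $\kappa_{f_i}$ modulo $p^s$.

Choose a finite Galois extension of $K$ that contains the $u_i$ and splits the $x_i$. The local ring of the adic space is henselian, and its residue field has the same Galois group as $K$. So the extension spreads out to a finite \'etale Galois cover $\cV'\to\cV$ of a neighbourhood. After shrinking $\cV$, the classes $x_i$ are induced from this cover. Approximate the $h_i$ by sections of $\cO^+(\cV)$ and the $u_i$ by functions on $\cV'$.

The strict inequalities in Lemma~\ref{lem:field} imply the corresponding weak inequalities at every point of the fibre, of any rank. These are finitely many open conditions, and $\cV'\to\cV$ is closed. After shrinking $\cV$ again, they hold on all of $\cV'$. The cocycle $\lambda(x_i-h_ix_k)$ is then the coboundary of $u_i$ in $\cO^+(\cV')/\varpi$.
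\end{proof}

\subsection{Globalization}

Let $W$ be projective and let $F$ be an abelian sheaf on $W_\et$. Say that a class in $H^n(W_\et,F)$ has \emph{level at most $l$} if it is the image of a class in $H^n(|W|,P)$ under some morphism $\nu^{-1}P\to F$ in the derived category. Here $P$ is a bounded complex of abelian sheaves on $|W|$ with no cohomology in degrees greater than $l$.

This property is preserved by pullback and by maps of sheaves. Levels add under cup product, as one sees from $P\otimes^L_\Z P'$. By (F2),
\begin{equation}\label{eq:level}
\text{a class of degree $n$ and level at most $l$ vanishes if } n>l+\dim W.
\end{equation}

Let $j\colon U\to X$ be the inclusion.

\begin{lem}\label{lem:omega}
There is $\omega\in H^3(X_\et,j_!\Lambda)$ such that $\omega|_U=\pm6\bx$ and the class $36\lambda^3\omega\in H^3(X_\et,j_!\cR)$ has level at most $1$.
\end{lem}

\begin{proof}
\emph{Step 1: two complexes.} On $U_\et$, choose an extension $0\to\Lambda\to\cE\to\Lambda^3\to0$ of $\Lambda$-modules with class $(x_1,x_2,x_3)$. Tensor it with $\cR$ and push out along multiplication by $\lambda$. This gives an extension $0\to\cR\to\cE^+\to\cR^3\to0$ with class $(\lambda x_1,\lambda x_2,\lambda x_3)$. We obtain a map of complexes in degrees $0$ and $1$,
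\[
\cK=[\cE\to\Lambda^3]\longrightarrow\cK^+=[\cE^+\to\cR^3].
\]
On $|U|$, put $P=(\nu_*\cK)^{\otimes3}$ and $P^+=(\nu_*\cK^+)^{\otimes3}$. Here $\nu_*$ is applied termwise. The tensor products are underived, and are taken over $\Lambda$ and over $\nu_*\cR$ respectively.

The extensions split \'etale locally. So $\Lambda\to\cK^{\otimes3}$ and $\cR\to(\cK^+)^{\otimes3}$ are quasi-isomorphisms. We get a commutative square in the derived category:
\begin{equation}\label{eq:square}
\begin{array}{ccl}
\nu^{-1}P&\longrightarrow&\Lambda\\
\downarrow&&\downarrow{\scriptstyle\lambda^3}\\
\nu^{-1}P^+&\longrightarrow&\cR .
\end{array}
\end{equation}
The group $S_3$ acts on $P$ and $P^+$, with the usual signs. The horizontal maps in \eqref{eq:square} are invariant under this action. Precomposing them with $\sym=\sum_{\tau\in S_3}\tau$ therefore multiplies them by $6$.

Let $\eps_1,\eps_2,\eps_3$ be the standard basis of $\Lambda^3$ or of $\cR^3$. These elements have odd degree. Hence $\sym$ kills every pure tensor in which some $\eps_i$ occurs twice.

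\emph{Step 2: construction of $\omega$.} The global cocycle $\sym(\eps_1\otimes\eps_2\otimes\eps_3)$ defines a class $\alpha\in H^3(|U|,P)$. Its image in $H^3(U_\et,\Lambda)$ is $\pm6\bx$. We show that $\alpha$ vanishes near the boundary of $U$.

The connected components of $\Sigma$ have disjoint open neighbourhoods in $|Y|$, because they have such neighbourhoods in the compact Hausdorff Berkovich space. By intersecting translates we may assume that $Q$ permutes the neighbourhoods. Their $Q$-orbits descend to disjoint open sets $\cN_\beta\subset|X|$, whose union $\cN$ contains $X\smallsetminus U$.

Over $\cN_\beta\cap U$, the structure group of our $\Lambda^3$-torsor reduces to the image of the stabilizer of a component. By Lemma~\ref{lem:boundary}, $x_i=hx_k$ on this open set for some $i\ne k$. So $\eps_i-h\eps_k=du$ for a section $u$ of $\cE$ over it. If $l$ is the third index, then our cocycle equals $\pm\sym(\eps_k\otimes du\otimes\eps_l)$ there. This is a coboundary.

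Thus $\alpha$ vanishes on $\cN\cap U$. By Mayer--Vietoris for $|X|=|U|\cup\cN$, it extends to a class $\tilde\alpha\in H^3(|X|,j_!P)$. Let $\omega$ be the image of $\tilde\alpha$ in $H^3(X_\et,j_!\Lambda)$.

\emph{Step 3: $\sym$ kills the cohomology sheaves of $P^+$ in degrees $2$ and $3$.} Let $[E\to R^3]$ be the stalk of $\nu_*\cK^+$ at a point. By Lemma~\ref{lem:local}, after renumbering there are $u_2,u_3\in E$ with $du_i=\eps_i-h_i\eps_1$. The stalk is therefore the direct sum of two complexes:
\[
[Ru_2\oplus Ru_3\xrightarrow{\ \sim\ }R\,du_2\oplus R\,du_3]\qquad\text{and}\qquad D=[d^{-1}(R\eps_1)\to R\eps_1].
\]
The first is contractible. So the inclusion of $D^{\otimes3}$ in the stalk of $P^+$ is a homotopy equivalence, and it commutes with $\sym$. In degrees at least $2$, the complex $D^{\otimes3}$ is spanned by tensors in which $\eps_1$ occurs twice. These are killed by $\sym$.

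\emph{Step 4.} Let $\alpha^+\in H^3(|X|,j_!P^+)$ be the image of $\tilde\alpha$. By Step 3, $\sym\alpha^+$ lifts to $H^3(|X|,\tau_{\le2}j_!P^+)$. By Step 3 again, $\sym^2\alpha^+$ lifts to $H^3(|X|,\tau_{\le1}j_!P^+)$. By \eqref{eq:square}, the image of $\sym^2\alpha^+$ in $H^3(X_\et,j_!\cR)$ is $36\lambda^3\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
By (F1) we may regard $\omega$ as a class in the algebraic group $H^3_c(U_\C,\Lambda)$, with image $\pm6\bx$ in $H^3(U_\C,\Lambda)$. Put $\Omega=m\cdot(\omega\times\omega\times\omega)$. Then (a) holds with $c=\pm6^3m$, by \eqref{eq:constants}.

For (b), let $\overline W$ be the closure of $W$ in $X^3$, and let $j'\colon W\to\overline W$ be the inclusion. Pull back the class $36\lambda^3\omega$ along the three projections $\overline W\to X$ and multiply. The resulting class
\[
6^6\lambda^9\,(\omega\times\omega\times\omega)|_{\overline W}\in H^9(\overline W_\et,j'_!\cR)
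\]
has level at most $3$. Since $9>3+5$, it vanishes by \eqref{eq:level}.

In case (II), this says that $\Omega|_W$ maps to zero in $H^9(\overline W_\et,j'_!\cO^+/p^s)$. In case (I), apply the map $\cO^+/p^{1/2}\to\cO^+/p$ given by multiplication by $p^{1/2}$. It shows that $p^{19/20}\,\Omega|_W$ maps to zero in $H^9(\overline W_\et,j'_!\cO^+/p)$. In both cases (F3) gives
\[
\Omega|_W\otimes p^{39/40}=0\quad\text{in}\quad H^9_c(W,\Lambda)\otimes_{\Z_p}\cO_{\C_p}.
\]
If $\Omega|_W$ had order $p^e>1$, then by flatness it would generate a copy of $\cO_{\C_p}/p^e$. That module is not killed by $p^{39/40}$. So $\Omega|_W=0$.
\end{proof}

\section{Construction of the cycles}\label{sec:cycles}

\subsection{Curves over finite fields}

Let $e_a,e'_a$ $(a=1,2,3)$ be a symplectic basis of $\Z_p^6$. Choose $t_a\in1+N^2\Z_p$ such that the six numbers $t_a^{\pm1}$ are distinct. Define $\gamma$ by
\[
\gamma e_a=t_ae_a,\qquad\gamma(e_a+Ne'_a)=t_a^{-1}(e_a+Ne'_a).
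\]
Then $\gamma\in\Sp_6(\Z_p)$ and $\gamma\equiv1\pmod N$. Simple eigenvalues and their eigenlines vary continuously. So there is an integer $R\ge r$ with the following property.

\begin{itemize}
\item[$(*)$] Every symplectic similitude $\varphi\equiv\gamma\pmod{p^R}$ has six linearly independent eigenvectors $v_a,v'_a\in\Z_p^6$ with $v_a\equiv v'_a\equiv e_a\pmod N$ and $\langle v_a,v'_a\rangle\ne0$.
\end{itemize}

The eigenvalues are then congruent to $1$ modulo $N$. The product of the eigenvalues of $v_a$ and $v'_a$ is the multiplier of $\varphi$. Put $O=\Z[1/p,\zeta_{p^R}]$.

\begin{lem}\label{lem:curve}
For all but finitely many maximal ideals $\mathfrak l\subset O$, there are a finite extension $\F_q$ of $O/\mathfrak l$, a pointed ordinary nonhyperelliptic curve $C$ of genus $3$ over $\F_q$, and classes $w_1,w_2,w_3\in H^1(C,\Z/N)$ vanishing at the marked point, with the following properties.
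\begin{enumerate}
\item Frobenius has six linearly independent eigenvectors $v_a,v'_a\in H^1(C_{\overline\F_q},\Z_p)$. Both $v_a$ and $v_a'$ reduce to $w_a$ modulo $N$. Their eigenvalues are congruent to $1$ modulo $N$ and have product $q$.
\item The class $\int_Cw_1w_2w_3\in H^1(\F_q,\Z/N)$ is nonzero modulo $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal M$ be the fine moduli scheme over $O$ of pointed smooth curves of genus $3$ with a symplectic basis $(e_a,e'_a)$ of $H^1(-,\Z/N)$. Let $\pi\colon\mathcal C\to\mathcal M$ be the universal curve. There is a unique $w_a\in H^1(\mathcal C,\Z/N)$ that restricts to $e_a$ on geometric fibres and vanishes on the marked section. Put
\[
\vartheta=\pi_*(w_1w_2w_3)\bmod p\ \in H^1(\mathcal M,\Z/p).
\]
The symplectic bases modulo $p^R$ that lift the given basis form a torsor over $\mathcal M$ under the group $\Delta=\ker(\Sp_6(\Z/p^R)\to\Sp_6(\Z/N))$. Let $\mathcal M'\to\mathcal M$ be its fibre product with the $\Z/p$-torsor $\vartheta$.

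We claim that $\mathcal M'_\C$ is connected. The fundamental group of $\mathcal M(\C)$ is the level $N$ subgroup of the pointed mapping class group. It surjects onto $\Delta$, and the Torelli group lies in the kernel. On an element of the Torelli group, $\vartheta$ is, up to sign, the triple cup product $w_1w_2w_3$ evaluated on the mapping torus. This equals the Johnson homomorphism paired with $w_1\wedge w_2\wedge w_3$ \cite[\S\S1--2]{CF}. The Johnson homomorphism maps the pointed Torelli group onto $\bigwedge^3H_1(-,\Z)$ \cite{Jo}, and $w_1\wedge w_2\wedge w_3$ is nonzero modulo $p$. So the monodromy group is all of $\Delta\times\Z/p$. This proves the claim.

Hence the fibre of $\mathcal M'$ at almost every $\mathfrak l$ is geometrically irreducible. The ordinary nonhyperelliptic curves form a nonempty open subset of the corresponding fibre of $\mathcal M$. Apply the Chebotarev theorem for varieties over finite fields. For large $q$, every conjugacy class of $\Delta\times\Z/p$ is the Frobenius class of an $\F_q$-point of that open subset. Choose a point at which $\vartheta\ne0$ and Frobenius acts by $\gamma$ modulo $p^R$ in a basis lifting the level structure. Then (2) holds, and (1) follows from $(*)$.
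\end{proof}

\subsection{Proof of Proposition~\ref{prop:cycles}}

Enlarge $K_0$ so that it contains $\zeta_{p^R}$. A finitely generated field of characteristic zero embeds in $\Q_\ell$ for infinitely many primes $\ell$ \cite{Ca}. Choose such an embedding with $\ell$ odd and $\ell\ne p$, such that Lemma~\ref{lem:curve} applies to the induced prime of $O$. Take $C/\F_q$ from that lemma, and put $L=W(\F_q)[1/\ell]$. The algebraically closed fields $\overline L$ and $\C$ have the same transcendence degree over $K_0$. So we may identify them over $K_0$.

\emph{Step 1: nine classes on an abelian variety.} Let $J$ be the Jacobian of $C$. The lattice spanned by the $v_a$ and $v'_a$ is stable under Frobenius. So there is an isogeny $J\to J'$ over $\F_q$ that identifies $H^1(J'_{\overline\F_q},\Z_p)$ with this lattice. On $A=J\times J'$, consider the classes
\[
x_{a1}=\mathrm{pr}_1^*v_a\equiv\mathrm{pr}_1^*v'_a,\qquad x_{a2}=\mathrm{pr}_2^*v_a,\qquad x_{a3}=\mathrm{pr}_2^*v'_a\qquad\pmod N
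\]
for $a=1,2,3$. They are invariant under Frobenius. So they come from unique classes in $H^1(A,\Z/N)$ that vanish at the origin. The six classes $x_{a2},x_{a3}$ form a basis of $H^1(J'_{\overline\F_q},\Z/N)$.

\emph{Step 2: each $x_{ai}x_{aj}\in H^2(A,\mu_N)$ with $i<j$ is the class of a line bundle.} Over $\overline\F_q$, these three products are the reductions of
\[
\mathrm{pr}_1^*v'_a\cup\mathrm{pr}_2^*v_a,\qquad
\mathrm{pr}_1^*v_a\cup\mathrm{pr}_2^*v'_a,\qquad
\mathrm{pr}_2^*v_a\cup\mathrm{pr}_2^*v'_a.
\]
Frobenius acts on each of these by $q$. By Tate's theorem \cite{Ta}, each is a $\Z_p$-linear combination of classes of line bundles on $A$. The integral form of Tate's theorem used here follows from the rational one. Indeed, $\NS(A_{\overline\F_q})\otimes\Z_p$ is saturated in $H^2$, and $\Pic A$ surjects onto the Galois invariants of $\NS(A_{\overline\F_q})$ by Lang's theorem.

It remains to show that the kernel of $H^2(A,\mu_N)\to H^2(A_{\overline\F_q},\mu_N)$ consists of classes of line bundles. This kernel is $H^1(\F_q,A^\vee[N])$. Its order is $|A^\vee(\F_q)[N]|=|A^\vee(\F_q)/N|$. The group $A^\vee(\F_q)/N$ injects into it, since the N\'eron--Severi group is torsion-free. So the two groups are equal.

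\emph{Step 3: lifting.} Let $\widetilde J$ and $\widetilde J'$ be the Serre--Tate canonical lifts over $W(\F_q)$, and put $\widetilde A=\widetilde J\times\widetilde J'$. Every line bundle on an ordinary abelian variety lifts to its canonical lift \cite[Appendix, Theorem 1]{MS}. By proper base change, $H^*(\widetilde A,\Z/N)=H^*(A,\Z/N)$. So the classes $x_{ai}$ lift uniquely, and the conclusion of Step 2 holds on $\widetilde A$.

The principal polarization of $J$ lifts as well. The Torelli map from deformations of $C$ to deformations of its polarized Jacobian is an isomorphism. Indeed, both deformation spaces are smooth of relative dimension $6$, and the cotangent map $\mathrm{Sym}^2H^0(\Omega^1_C)\to H^0((\Omega^1_C)^{\otimes2})$ is bijective for a plane quartic \cite{OS}. So $\widetilde J$ is the Jacobian of a lift $\widetilde C$ of $C$. The marked point lifts by smoothness, and it gives an Abel--Jacobi map $\widetilde C\to\widetilde J$.

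Let $Z=(\widetilde C\times\widetilde J')_L$, and pull the classes $x_{ai}$ back to $Z$. The class $x_{a1}$ comes from the lift of $w_a$. By the K\"unneth formula for traces,
\[
\int_Z\ \prod_{a=1}^3x_{a1}x_{a2}x_{a3}=(\text{unit})\cdot\int_{\widetilde C_L}w_1w_2w_3 .
\]
The last integral is the image of $\int_Cw_1w_2w_3$ under the injection $H^1(\F_q,\Lambda)\to H^1(L,\Lambda)$. By Lemma~\ref{lem:curve}(2), it has order $p^s$.

\emph{Step 4: the map to $U^3$.} Fix $a$, and let $Z_a\to Z$ be the $Q$-torsor with coordinates $x_{a1},x_{a2},x_{a3}$. The three Brauer classes vanish, so the twist of $Y$ by $Z_a$ has the form
\[
\mathbb P(E_{12})\times_Z\mathbb P(E_{13})\times_Z\mathbb P(E_{23}).
\]
Here the $E_{ij}$ are vector bundles of rank $N$, and $\mathbb P$ denotes the bundle of lines. After twisting by an ample line bundle, we may assume that the $E_{ij}$ are globally generated.

In the total space of $\bigoplus E_{ij}$, consider the vectors that have a zero component or lie over the twisted nonfree locus. By Lemma~\ref{lem:codim}, they form a closed set of codimension greater than $4=\dim Z$ in each fibre. Since $L$ is infinite, some section over $L$ avoids this set. That section gives a $Q$-equivariant map from $Z_a$ to the free locus of $Y$. It descends to a morphism $f_a\colon Z\to U_L$ with $f_a^*x_i=x_{ai}$ modulo $p^s$. Take $f=(f_1,f_2,f_3)$. \qed

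\section{Finite groups}\label{sec:finite}

We use two standard facts \cite{T1,EG}. First, if $G$ acts on an invariant open subset $V^\circ$ of a representation, then $CH^*BG\to CH^*_G(V^\circ)$ is surjective. Second, the Chow ring of a torsor under a product of general linear groups, over a smooth base, is the Chow ring of the base modulo the Chern classes of positive degree.

\begin{lem}\label{lem:torus}
Let $G\subset G'$ be a normal subgroup such that $G'/G$ is a torus. Then $CH^iBG$ is finitely generated for all $i\le n$ if and only if the same holds for $G'$. This is also true modulo $p$.
\end{lem}

\begin{proof}
By the second fact, $CH^*BG$ is the quotient of $CH^*BG'$ by finitely many elements of degree one. Use induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{thm:U}, $CH_4(X^3)$ is not finitely generated. We have $X^3=(V\smallsetminus0)^9/\GG^3$. Each stabilizer $S\subset\GG^3$ for this action embeds in $Q^3$. There are only finitely many such $S$, since $\GG^3$ has only finitely many elements of order dividing $N$.

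The vectors with stabilizer exactly $S$ form an open subset $V_S$ of the linear space $(V^9)^S$. Let $G_S$ be the normalizer of $S$ in $\GG^3$, divided by $S$. It acts freely on $V_S$, and the varieties $V_S/G_S$ stratify $X^3$. By the localization sequence, some stratum has a Chow group that is not finitely generated. By the first fact, so does $BG'$ for the corresponding group $G'=G_S$.

The group $G'$ is a central extension of a finite abelian group killed by $N$, by a torus. Lift generators of the finite quotient to elements of $p$-power order. The lifts generate a finite $p$-group $G$ of class at most two. This group is normal in $G'$, and the quotient is a torus. By Lemma~\ref{lem:torus}, some $CH^iBG$ is not finitely generated. It is killed by $|G|$, so $CH^i(BG)/p$ is infinite. The group $G$ is not abelian, since abelian groups have finitely generated Chow rings.

In case (I), $U^3$ is the stratum with $S=1$, and it has dimension $9p-9$. So $CH^{9p-13}B(\GG^3)$ is not finitely generated. The elements
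\[
\bigl(\zeta_p^{c_{ij}}\mathsf A^{x_i(q)}\mathsf B^{x_j(q)}\bigr)_{i<j},\qquad c_{ij}\in\Z/p,\quad q\in Q,
\]
form a normal subgroup of $\GG$ isomorphic to $B_p$, and the quotient is a torus. Apply Lemma~\ref{lem:torus} to $B_p^3\subset\GG^3$.
\end{proof}

\section{Connected groups}

Write $Ch^*=CH^*/p$. Call a linear algebraic group $H$ \emph{Chow-finite} if $Ch^iBH$ is finite for every $i$. The group $G'$ of \S\ref{sec:finite} is not Chow-finite, by Lemma~\ref{lem:torus}. We will realize it as a direct factor of a centralizer in a connected group.

\begin{lem}\label{lem:centralizer}
If $H$ is Chow-finite and $A\subset H$ is a finite abelian $p$-subgroup, then the centralizer $Z_H(A)$ is Chow-finite.
\end{lem}

\begin{proof}
By induction on the number of generators, we may assume that $A=\langle a\rangle$.

Suppose first that $a$ has order $p$. Embed $H$ in $\GL_n$, and let $A$ act on $F=\GL_n/H$ by left translation. Since $\GL_n$ is open in the space of matrices, $Ch^*_A(F)=Ch^*_{A\times H}(\GL_n)$ is a quotient of $Ch^*B(A\times H)=(Ch^*BH)[y]$. So it is finite in each degree.

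The group $M=Z_{\GL_n}(A)$ is a product of general linear groups. Taking $A$-invariants of tangent spaces shows that every $M$-orbit in the smooth fixed locus $F^A$ is open. So $F_0=M/Z_H(A)$ is a connected component of $F^A$. The normal bundle of $F_0$ has no trivial weight. Its equivariant Euler class in $Ch^*_A(F_0)=(Ch^*F_0)[y]$ therefore has invertible leading coefficient, and so is not a zero divisor. By the self-intersection formula, the pushforward from $Ch^*_A(F_0)$ to $Ch^*_A(F)$ is injective. Hence $Ch^*F_0$ is finite. It is the quotient of $Ch^*BZ_H(A)$ by finitely many Chern classes of positive degree. So $Z_H(A)$ is Chow-finite.

Now let $a$ have larger order. By induction on the order, $H_1=Z_H(a^p)$ is Chow-finite. Choose $t\in\Gm$ of the same order as $a$, and put $H_2=(H_1\times\Gm)/\langle(a^p,t^p)\rangle$. This group is Chow-finite by Lemma~\ref{lem:torus}. The image of $(a,t)$ in $H_2$ has order $p$, so its centralizer is Chow-finite. That centralizer contains $Z_H(a)$ as a normal subgroup, and the quotient is a torus. Apply Lemma~\ref{lem:torus} again.
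\end{proof}

\begin{lem}\label{lem:realize}
Let $G'$ be a central extension of a finite abelian group $\Pi$, killed by $N$, by a torus $T'$. There are a connected reductive group $H$ and a subgroup $A\cong(\Z/N)^3$ of $H$ such that $G'$ is a direct factor of $Z_H(A)$. The derived group of $H$ is a central quotient of a product of groups $\SL_{p^e}$.
\end{lem}

\begin{proof}
Write $\Alt$ for the group of alternating bilinear forms with values in $\Q/\Z$. Central extensions of a finite abelian group by a complex torus are classified by their commutator pairings. For a character $\tau$ of $T'$, let $\psi_\tau\in\Alt(\Pi)$ be the commutator pairing of $G'$ composed with $\tau$.

\emph{Step 1: the group.} Let $A=(\Z/N)^3$, with coordinates $\alpha_1,\alpha_2,\alpha_3$, and put $E=\Pi\oplus A$. Let $I$ be the set of triples $k=(n,\xi,\eta)$, where $n>1$ divides $N$ and $(\xi,\eta)\colon E\to(\Z/n)^2$ is a homomorphism that is surjective on $A$. Put $n_k=n$ and $\psi_k=(\xi\wedge\eta)/n\in\Alt(E)$. The forms $\psi_k$ generate
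\begin{equation}\label{eq:alt}
\Alt(E)=\Alt(A)\oplus\Hom(\Pi\otimes A,\Q/\Z)\oplus\Alt(\Pi).
\end{equation}
To obtain the three summands in turn, use the triples $(N,\alpha_i,\alpha_j)$, $(N,\theta+\alpha_i,\alpha_j)$ and $(n,\theta+\alpha_i,\theta'+\alpha_j)$. Here $\theta$ and $\theta'$ are homomorphisms defined on $\Pi$.

The lattice
\[
\mathcal L=\Bigl\{(\chi,\tau)\in\Z^I\times X^*(T'):\ \sum_k\chi_k\psi_k=\psi_\tau\Bigr\}
\]
has finite index in $X^*(\Gm^I\times T')$. Let $D$ be the common kernel of its elements, and put
\[
H=\Bigl(\prod_{k\in I}\GL_{n_k}\times T'\Bigr)\Big/D.
\]
The centre of $H$ is a torus $S$ with character lattice $\mathcal L$. The quotient $H/S=\prod\PGL_{n_k}$ contains the standard subgroup $W=\prod(\Z/n_k)^2$, and the maps $(\xi,\eta)$ embed $E$ in $W$.

On the preimage of $W$ in $H$, the commutator pairing composed with $(\chi,\tau)$ is
\[
(g,g')\longmapsto\sum_k\chi_k\det(g_k,g'_k)/n_k.
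\]
On $E$ this equals $\psi_\tau$. The projection $\mathcal L\to X^*(T')$ is surjective, so it splits. Therefore the preimage $\widetilde E\subset H$ of $E$ is isomorphic to $G'\times A\times(\text{a torus})$. This embeds $A$ in $H$, and $\widetilde E\subset Z_H(A)$. We show that $\widetilde E=Z_H(A)$.

\emph{Step 2: the centralizer.} The standard subgroup $(\Z/n)^2$ is its own centralizer in $\PGL_n$. So an element of $Z_H(A)$ maps to some $g\in W$. Define $d_k\in A^*=\Hom(A,\Q/\Z)$ by $d_k(a)=\det(g_k,a_k)/n_k$. Since $A$ surjects onto $(\Z/n_k)^2$, the character $d_k$ determines $g_k$.

Commutation with $A$ gives $\sum\chi_kd_k=0$ whenever $\sum\chi_k\psi_k=0$. So there is a homomorphism $\delta\colon\Alt(E)\to A^*$ with $\delta(\psi_k)=d_k$. It has the following property:
\begin{equation}\label{eq:plane}
\delta(\psi_k)\text{ lies in the span of }(\xi/n)|_A\text{ and }(\eta/n)|_A,\text{ for every }k=(n,\xi,\eta).
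\end{equation}
We show that any $\delta$ satisfying \eqref{eq:plane} is a contraction $\psi\mapsto\psi(e,-)|_A$ with $e\in E$. This gives $g=e$ and finishes the proof. Contractions satisfy \eqref{eq:plane}, so we may subtract them freely. We identify $A^*$ with $\Hom(A,\Z/N)$ and drop the denominators $N$.

By \eqref{eq:plane}, we can write $\delta(\alpha_i\wedge\alpha_j)=c_{ij}\alpha_j-c_{ji}\alpha_i$. For $\{i,j,l\}=\{1,2,3\}$, applying \eqref{eq:plane} to $\alpha_i\wedge(\alpha_j+\alpha_l)$ gives $c_{ij}=c_{il}$. So on $\Alt(A)$, the map $\delta$ is contraction with an element of $A$. Subtract this contraction.

Next let $\theta\in\Hom(\Pi,\Z/N)$, and let $\alpha,\alpha',\alpha''$ be any basis of $A^*$. Then
\[
\delta(\theta\wedge\alpha)=\delta((\theta+\alpha')\wedge\alpha)=\delta((\theta+\alpha'')\wedge\alpha)\in\langle\alpha,\alpha'\rangle\cap\langle\alpha,\alpha''\rangle=\langle\alpha\rangle.
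\]
So the endomorphism $\alpha\mapsto\delta(\theta\wedge\alpha)$ of $A^*$ is a scalar. This scalar is additive in $\theta$, so it equals $\theta(e)$ for some $e\in\Pi$. Subtract the contraction with $e$. Now $\delta$ vanishes on the first two summands of \eqref{eq:alt}.

Finally, $\delta((\theta\wedge\theta')/n)=\delta(\psi_k)$ for $k=(n,\theta+\alpha_i,\theta'+\alpha_j)$ and any $i\ne j$. By \eqref{eq:plane}, this element lies in all three coordinate planes of $A^*$, so it is zero. Thus $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Apply Lemma~\ref{lem:realize} to the group $G'$ of \S\ref{sec:finite}. Then $Ch^*BG'$ is a direct summand of $Ch^*BZ_H(A)$, so $Z_H(A)$ is not Chow-finite. By Lemma~\ref{lem:centralizer}, $H$ is not Chow-finite. By Lemma~\ref{lem:torus}, neither is its derived group, which is connected and semisimple of the stated form.
\end{proof}

\end{document}
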